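\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{amsthm,thmtools,thm-restate}

\declaretheorem[name=Theorem]{theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\declaretheorem[name=Lemma,numberlike=theorem]{lemmalpha}
\declaretheorem[name=Lemma]{lemma}
\declaretheorem[name=Claim,numberlike=lemma]{claim}
\declaretheorem[name=Remark,style=definition,numberlike=lemma]{remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\On}{\mathsf{On}}
\newcommand{\Off}{\mathsf{Off}}
\newcommand{\lit}{\mathsf{lit}}
\newcommand{\cell}{\mathsf{cell}}

\title{Materialization of Shares and a Superpolynomial\\ Lower Bound for Secret Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the size of shares in secret sharing schemes for general access
structures. We construct explicit structures on $n$ participants for which every
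scheme, linear or not, has a share whose entropy is at least
$n^{(1/4-o(1))\log\log n}$ times the entropy of the secret. The best published
lower bound is linear in $n$, which is also the most that Shannon inequalities can
give. Our structures are computed by monotone circuits of nearly quadratic size,
and the bound persists when correctness and privacy are imperfect.
The main tool is adapted from the work of Matveev and Romashchenko on the
Ingleton inequality. Many conditionally independent copies, followed by the
Ahlswede--K\"orner reduction, turn the contribution of a group of participants
into a single share of small entropy.
\end{abstract}

\section{Introduction}\label{s:intro}
This paper is about lower bounds for secret sharing that do not follow from the
Shannon inequalities. We have two aims:
\begin{enumerate}[label=(\Roman*)]
\item\label{obj:i} to prove that some access structures need shares of
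  superpolynomial size;
\item\label{obj:ii} to find a way of applying the Copy Lemma repeatedly, so that
  the gains from successive applications multiply.
\end{enumerate}
Objective~\ref{obj:i} is a long-standing open problem of information-theoretic
cryptography, see~\cite{beimel-survey,applebaum-nir}. We reach it by way of
Objective~\ref{obj:ii}.

\subsection{The size of shares}
Let us recall the setting. An \emph{access structure} on a finite set $P$ of
participants is a family $\Gamma\subset 2^P$ closed under taking supersets. Its
members are called \emph{authorized}. We identify $\Gamma$ with a monotone Boolean
function. A (perfect) \emph{secret sharing scheme} for $\Gamma$ consists of jointly
distributed random variables, the secret $S$ and the shares $(X_z)_{z\in P}$, such
that $H(S)>0$ and
\[
  H(S|X_A)=0\ \text{ for } A\in\Gamma,
  \qquad
  H(S|X_B)=H(S)\ \text{ for } B\notin\Gamma .
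\]
The \emph{information ratio} $\sigma(\Gamma)$ is the infimum of
$\max_z H(X_z)/H(S)$ over all such schemes. A lower bound on $\sigma(\Gamma)$
applies to secrets of every length. In particular, it bounds the number of bits in
the longest share of a one-bit secret.

Secret sharing was introduced by Blakley~\cite{blakley} and Shamir~\cite{shamir}.
Every access structure has a scheme~\cite{isn}, and a monotone formula gives a
scheme whose information ratio is at most the size of the
formula~\cite{benaloh-leichter}. For general structures on $n$ participants all
known schemes are exponential. A recent construction of Nir~\cite{nir} has shares
of size $2^{0.496n+o(n)}$, and Beimel~\cite{beimel-survey} conjectured that
exponential size is necessary.

For \emph{linear} schemes, superpolynomial~\cite{bgw} and
exponential~\cite{pitassi-robere} lower bounds are known; see also~\cite{bbpt} for
multi-linear schemes. These proofs use linear algebra and do not apply to
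arbitrary distributions. For unrestricted schemes, Csirmaz~\cite{csirmaz97} proved
the bound $\Omega(n/\log n)$. It stood for about thirty years, until
Williamson~\cite{williamson} improved it to $\Omega(n)$.

\subsection{Information inequalities and their limits}
The bounds of Csirmaz and Williamson follow from monotonicity and submodularity of
entropy. Csirmaz~\cite{csirmaz97} showed that these properties cannot give a bound
larger than $n$. An entropic proof of a stronger bound must therefore use
non-Shannon-type inequalities, the first of which was found by Zhang and
Yeung~\cite{zhang-yeung}.

Such inequalities have improved the bounds for specific small structures by
constant factors. They have been used both explicitly~\cite{blp} and through the
lemmas that generate them~\cite{fkmp,gurpinar}. They also have limits. Beimel and
Orlov~\cite{beimel-orlov} proved that inequalities in four or five variables give
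at most linear bounds. Mart\'in, Padr\'o and Yang~\cite{mpy} proved that
inequalities in any bounded number of variables give at most polynomial bounds.
The argument below involves a number of auxiliary variables that grows with $n$.

\subsection{Main technical results}
Logarithms are binary, and the size of a circuit is the number of its wires.

\begin{restatable}{theorem}{thmain}\label{th:main}
For every sufficiently large $n$ there is an access structure $\Gamma_n$ on $n$
participants, computed by an explicit monotone circuit of size $n^{2+o(1)}$, such
that
\[
  \sigma(\Gamma_n)\ge n^{(1/4-o(1))\log\log n}.
\]
\end{restatable}

Circuits of constant depth suffice to exceed any given polynomial.

\begin{restatable}{theorem}{thconst}\label{th:const}
Fix an integer $J\ge1$. For every sufficiently large $n$ there is an access
structure $\Gamma$ on $n$ participants, computed by a monotone circuit of unbounded
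fan-in, depth $2^{J+1}-2$ and size $n^{2+o(1)}$, such that
\[
  \sigma(\Gamma)\ge n^{J/2}/(\log n)^{O(1)} .
\]
\end{restatable}

Theorem~\ref{th:main} is a special case of an inequality that holds for all
distributions.

\begin{restatable}{theorem}{throbust}\label{th:robust}
Let $\Gamma_n$ be the structure from Theorem~\ref{th:main}. For all jointly
distributed random variables $S$ and $(X_z)$,
\[
  \min_{A\in\Gamma_n} I(S:X_A)-\max_{B\notin\Gamma_n} I(S:X_B)
  \le n^{-(1/4-o(1))\log\log n}\cdot\max_z H(X_z)+o(1)\cdot H(S),
\]
where the terms $o(1)$ depend only on $n$.
\end{restatable}

\begin{remark}
By Theorem~\ref{th:robust}, the lower bound holds as soon as the authorized sets
know a constant fraction of $H(S)$ more than the unauthorized ones. This covers
statistical schemes with a uniform secret and a small constant error. The
left-hand side is the advantage of a \emph{partial} scheme in the sense of Jafari
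and Khazaei~\cite{jafari-khazaei}.
\end{remark}

\begin{remark}
If one-way functions exist, then every monotone circuit of polynomial size has a
\emph{computationally} secure scheme with shares of polynomial size. This is due to
Yao, see~\cite{vinod}. Theorem~\ref{th:main} shows that Yao's result has no
information-theoretic analogue, and that the construction
of~\cite{benaloh-leichter} cannot be extended from formulas to circuits. We do not
prove the exponential bound conjectured in~\cite{beimel-survey}.
\end{remark}

\subsection{Methods and ideas}
Matveev and Romashchenko~\cite{mr} proved a robust form of the double Markov
lemma by the following construction, which has its roots in the work of
Mat\'u\v s~\cite{matus-inf}. One takes many conditionally independent copies of a
variable and applies the Ahlswede--K\"orner reduction to the tuple of copies. The
cost of the new variable grows linearly with the number of copies, and the
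information that it misses is inversely proportional to this number. Balancing
the two effects gives a square root.

We apply this construction to a composed access structure, where a block of
participants plays the role of one participant of an outer structure. A scheme for
the composition need not contain any variable that serves as the share of this
outer participant. We want to materialize such a share and keep its entropy small.
The bound on the missing information will come from a lower bound already proved
for the block.

We record such lower bounds in the following form. A \emph{test} on a finite set
$P$ is a pair $(A,D)$ of random subsets of $P$. In our applications both sets are
small, $A$ is authorized, and $P\setminus D$ is unauthorized. The test is
\emph{$(\alpha,\delta)$-hard} if
\begin{equation}\label{eq:hard}\tag{HARD}
  \E\,H(S|X_{P\setminus D},V)\le \E\,H(S|X_A,V)+\alpha K+\delta H(S|V)
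\end{equation}
for all jointly distributed $(X_z)_{z\in P}$, $S$, $V$ and all
$K\ge\max_z H(X_z|V)$. Here $\E$ denotes the average over the choice of the sets.

In the next lemma, $X_P$ is the block, and $U$ is what the participants outside
the block bring to the reconstruction of $S$.

\begin{restatable}{lemmalpha}{lstruct}\label{l:struct}
Let $(A,D)$ be an $(\alpha,\delta)$-hard test on $P$, and let $T\ge1$ be an
integer. Let $(X_P,S,U,V)$ satisfy $H(X_z|V)\le K$ for all $z\in P$. Then there is
a random variable $W$ such that
\begin{enumerate}[label=(\alph*)]
\item $W$ is obtained from $(X_P,V)$ by a channel;
\item $\E\,H(S|U,W,X_{P\setminus D},V)\le
       \E\,H(S|U,X_A,V)+\alpha K/T+\delta H(S|V)$;
\item $I(W:X_P|X_B,V)\le T\cdot I(U,S:X_P|X_B,V)$ for every $B\subset P$.
\end{enumerate}
\end{restatable}

Thus, once $X_{P\setminus D}$ is made public, $W$ can replace the block. The
variable $W$ consists of $T$ copies of the pair $(U,S)$, so the secret itself is
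copied. If all these secrets stayed hidden from $X_{P\setminus D}$, the block would
be sharing a secret $T$ times longer than $S$ with the same shares. This is what
\eqref{eq:hard} rules out.

Property~(c) is useful when $U$ carries little information on $X_D$. We arrange
this by adding one more layer to the access structure, which reduces the mutual
information between small sets of shares from about $K$ to about $K/n$
(Lemma~\ref{l:pin}). This step uses only Shannon inequalities. It combines the
chain-and-selectors argument of Csirmaz~\cite{csirmaz97} with conditioning on a
random set of variables, known as pinning or correlation
rounding~\cite{montanari,raghavendra-tan}. The layer is a monotone version of the
indexing gadget, familiar from lifting theorems~\cite{raz-mckenzie}.

Now compose an $(\alpha,\delta)$-hard test with itself and add this layer. Up to
factors $n^{o(1)}$, replacing the blocks costs $\alpha K/T$. The new shares have
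size $TK/n$, so the outer test contributes $\alpha TK/n$. For $T\approx\sqrt n$ the
coefficient $\alpha$ improves by a factor of about $\sqrt n$. Different blocks use
mostly the same participants, so the number of participants grows only by a factor
$n^{o(1)}$. The step can be repeated about $\frac12\log\log n$ times.

Lemma~\ref{l:struct} is proved in Section~\ref{s:construction}. The access
structures are defined in Section~\ref{s:circuit}, the induction is carried out in
Section~\ref{s:induction}, and the theorems are deduced in Section~\ref{s:bounds}.

\section{Preliminaries}\label{s:prelim}
\subsection{Notation}
All random variables take finitely many values. We write $[N]=\{0,\dots,N-1\}$ and
$X_B=(X_z)_{z\in B}$. The conditional mutual information is
$I(X:Y|Z)=H(X|Z)-H(X|Y,Z)$. Random sets that occur as subscripts, as
in~\eqref{eq:hard}, are parameters: the entropy is computed for each fixed value of
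the sets, and $\E$ averages the results.

We say that $W$ is \emph{obtained from $Z$ by a channel} if $W$ is a function of
$Z$ and of fresh randomness, independent of all variables introduced so far.
Different channels always use independent randomness. The elementary inequalities
that we need are listed in the Appendix.

\subsection{Copy lemma}
We use the Copy Lemma of~\cite{zhang-yeung,dfz} with many copies.

\begin{lemma}[Copy Lemma]\label{l:copy}
For every pair $(Z,R_0)$ and every $T\ge1$ there is a tuple $(R_1,\dots,R_T)$,
obtained from $Z$ by a channel, such that $R_0,R_1,\dots,R_T$ are independent and
identically distributed given $Z$.
\end{lemma}
\begin{proof}
Given the value of $Z$, draw $T$ independent samples from the conditional
distribution of $R_0$.
\end{proof}

\subsection{Ahlswede--K\"orner reduction}
A function on the subsets of a finite set $F$ is \emph{almost entropic} if it is a
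limit of functions $B\mapsto H(X_B)$, where $(X_z)_{z\in F}$ are random variables.
The following lemma is the only nonelementary result that we use without proof.

\begin{lemma}[Ahlswede--K\"orner reduction]\label{l:ak}
Let $f$ be almost entropic on $F$, and let $z\in F$. Subtract the number
$f(F)-f(F\setminus\{z\})$ from the values of $f$ on all sets that contain $z$. The
resulting function is almost entropic.
\end{lemma}

The lemma originates in~\cite{ahlswede-korner}, see also~\cite[Lemma~5]{mmrv}. The
form above is a special case of~\cite[Lemma~3]{matus-csirmaz}, which rests
on~\cite{matus-two}. Csirmaz~\cite{csirmaz26} used this form to rederive the
results of~\cite{mr} without tropical probability spaces, and we follow him in
this respect.

\section{Main construction}\label{s:construction}
As in~\cite{mr}, a new share is produced in two steps. Duplication creates a
variable that can replace a block. Reduction removes the part of its entropy that
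is unrelated to the other variables.

\subsection{Duplication: proof of Lemma~\ref{l:struct}}
\lstruct*
\begin{proof}
Put $(U_0,S_0)=(U,S)$. Apply the Copy Lemma to this pair over $(X_P,V)$, and let
\[
  W=\big((U_1,S_1),\dots,(U_T,S_T)\big).
\]
Property~(a) holds by construction, and (c) is an instance
of~\eqref{eq:app-copies}.

To prove~(b), write $\mathbf U=(U_0,\dots,U_T)$ and $\mathbf S=(S_0,\dots,S_T)$.
Since $H(X_z|\mathbf U,V)\le K$, we may apply~\eqref{eq:hard} to the secret
$\mathbf S$ and the condition $(\mathbf U,V)$:
\begin{equation}\label{eq:many-secrets}
  \E\,H(\mathbf S|X_{P\setminus D},\mathbf U,V)
  \le \E\,H(\mathbf S|X_A,\mathbf U,V)+\alpha K+\delta H(\mathbf S|\mathbf U,V).
\end{equation}
Each tuple $(U_t,S_t,X_P,V)$ is distributed as $(U,S,X_P,V)$. By subadditivity,
\[
  H(\mathbf S|X_A,\mathbf U,V)\le (T+1)H(S|U,X_A,V),
  \qquad
  H(\mathbf S|\mathbf U,V)\le (T+1)H(S|V).
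\]
The joint distribution of $(X_P,V)$ and the pairs $(U_t,S_t)$ is invariant under
permutations of these $T+1$ pairs. Hence~\eqref{eq:app-han} gives
\begin{align*}
  H(\mathbf S|X_{P\setminus D},\mathbf U,V)
  &\ge\sum_{t=0}^T H\big(S_t\,\big|\,(S_i)_{i\ne t},X_{P\setminus D},\mathbf U,V\big)\\
  &=(T+1)\,H(S|U,W,X_{P\setminus D},V).
\end{align*}
Substitute these three estimates in~\eqref{eq:many-secrets} and divide by $T+1$.
\end{proof}

\begin{remark}\label{r:no-D}
The channel that produces $W$ is determined by $T$ and the distribution of
$(X_P,S,U,V)$. It does not depend on the values taken by $A$ and $D$.
\end{remark}

\subsection{Reduction}
The entropy of $W$ can be very large, since property~(c) bounds only its mutual
information with the other variables. The next lemma shows that this is enough.

\begin{lemma}\label{l:reduce}
If a test is $(\alpha,\delta)$-hard, then~\eqref{eq:hard} holds for every
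\[
  K\ge\max_{z\in P} I(X_z:X_{P\setminus\{z\}},S\,|\,V).
\]
\end{lemma}
\begin{proof}
With $K=\max_z H(X_z|V)$, both sides of~\eqref{eq:hard} are continuous functions of
the entropy profile of $(X_P,S,V)$. So the inequality holds for all almost entropic
functions on the ground set $P\cup\{S,V\}$.

Apply Lemma~\ref{l:ak} to the given profile, once for each $z\in P$. A reduction at
one element does not change the number subtracted at another, so the number
subtracted at $z$ is $H(X_z|X_{P\setminus\{z\}},S,V)$. In the resulting function
the quantity $H(X_z|V)$ becomes $I(X_z:X_{P\setminus\{z\}},S|V)$. The quantities
$H(S|X_B,V)$, for $B\subset P$, are unchanged.
\end{proof}

\section{Iterated indexing with shared memory}\label{s:circuit}
\subsection{The circuit}
Let $m$ and $J$ be positive integers, with $m$ divisible by $4$. Put
\[
  d=2^J-1,\quad G=(m+1)^d,\quad \lambda=5G^2,\quad \rho=\lambda^{-J-1},\quad
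  T=2^{m/4},\quad N_t=T^2\lambda^{(J+2)t}.
\]
We call the pair $(m,J)$ \emph{admissible} if $\lambda^{(J+2)d}\le T$, and we
assume this from now on. Then
\begin{equation}\label{eq:params}
  1/T\le\rho\qquad\text{and}\qquad T^2\le N_t\le 2^m\ \text{ for } 0\le t\le d.
\end{equation}
An \emph{address} $x\in[N_t]$ is written with binary digits $x_1,\dots,x_m$.

The circuit has layers $P_0,\dots,P_d$. Each node $v\in P_t$ has a \emph{color}
$\chi(v)$, which is a word of length $t$ in the alphabet $\{0,\dots,m\}$. The layer
$P_0$ consists of one node, the root. The layer $P_{t+1}$ consists of
\begin{itemize}
\item the \emph{literals} $\lit(v,i,\beta)$, of color $\chi(v)i$, for $v\in P_t$,
  $1\le i\le m$ and $\beta\in\{0,1\}$;
\item the \emph{cells} $\cell(c,x)$, of color $c0$, for $c\in\{0,\dots,m\}^t$ and
  $x\in[N_t]$.
\end{itemize}
The \emph{children} of $v$ are its $2m$ literals and the cells $\cell(\chi(v),x)$.
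So a literal has one parent, while the cells are shared by all nodes of one color.
The \emph{descendants} of $v$ are $v$ itself, its children, their children, and so
on. Their colors begin with $\chi(v)$. For $v\in P_t$ and $x\in[N_t]$ define
\begin{align*}
  \On(v,x)&=\{\cell(\chi(v),x)\}\cup\{\lit(v,i,x_i):1\le i\le m\},\\
  \Off(v,x)&=\{\cell(\chi(v),x)\}\cup\{\lit(v,i,1-x_i):1\le i\le m\}.
\end{align*}
The node $v$ is true if and only if, for some address $x$, all nodes of $\On(v,x)$
are true.

Let $v\in P_a$ and $a\le b\le d$. A set $A\subset P_b$ \emph{activates} $v$ if $v$
is true when the true nodes of $P_b$ are exactly those of $A$. A set
$D\subset P_b$ \emph{blocks} $v$ if $P_b\setminus D$ does not activate $v$. The
access structure $\Gamma(m,J)$ has the participants $P_d$, and a set is authorized
if it activates the root.

\subsection{Activating and blocking sets}
For $v\in P_a$ we define random sets $A_b(v)\subset P_b$ by
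\[
  A_a(v)=\{v\},\qquad A_{t+1}(v)=\bigcup_{u\in A_t(v)}\On(u,x_u),
\]
where the addresses $x_u\in[N_t]$ are uniform and independent. A set of nodes is
\emph{rainbow} if its elements have distinct colors.

\begin{lemma}\label{l:circuit}
Let $v\in P_a$ and $a\le a'\le b\le d$.
\begin{enumerate}[label=(\alph*)]
\item $A_b(v)$ is a rainbow set of $(m+1)^{b-a}$ descendants of $v$, and it
  activates $v$. Given $A_{a'}(v)$, it is distributed as the union of independent
  sets $A_b(u)$, $u\in A_{a'}(v)$.
\item If $a<d$, then $\Off(v,x)$ blocks $v$. If $D'\subset P_{a'}$ blocks $v$, and
  $D_u\subset P_b$ blocks $u$ for each $u\in D'$, then $\bigcup_{u\in D'}D_u$
  blocks $v$.
\item If $z\in P_b$ is a descendant of a node $w\in P_a\setminus\{v\}$, then
  $\Pr[z\in A_b(v)]\le1/N_a$.
\item $|P_t|\le\rho N_t$ for all $t\le d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~(a) follows by induction on $b$. Indeed, each set $\On(u,x)$ is rainbow, and
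nodes of one layer with different colors have descendants of different colors.

For~(b), note that $\On(v,y)$ always meets $\Off(v,x)$. They share a cell if $x=y$,
and they share the literal $\lit(v,i,y_i)$ if $x_i\ne y_i$. The second assertion
follows from monotonicity.

We prove~(c) by induction on $b$. For $b=a$ the probability is zero. Let $b>a$. If
$z=\cell(c,x)$, then the probability is at most $1/N_{b-1}\le1/N_a$, because
$A_{b-1}(v)$ has at most one node of color $c$. If $z$ is a literal, then its only
parent is a descendant of $w$, and $z\in A_b(v)$ implies that this parent lies in
$A_{b-1}(v)$.

For~(d), we have $|P_0|=1\le\rho N_0$ by~\eqref{eq:params}, and inductively
\[
  |P_{t+1}|=2m|P_t|+(m+1)^tN_t\le(2m\rho+G)N_t\le\lambda N_t=\rho N_{t+1}.\qedhere
\]
\end{proof}

\subsection{Decorrelation by one layer}
Fix $t<d$. For each color $c$ of length $t$, independently, make the following
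random choices.
\begin{itemize}
\item Assign distinct addresses $x_u\in[N_t]$ to the nodes $u\in P_t$ of color $c$,
  uniformly at random. This is possible by Lemma~\ref{l:circuit}(d).
\item If $M$ addresses remain unused, choose $k$ uniformly in $\{0,\dots,M\}$. Then
  choose a uniformly random set $F_c$ of $k$ unused addresses.
\end{itemize}
Denote all these choices by $\omega$. For $B\subset P_t$ put
\[
  \On_\omega(B)=\bigcup_{u\in B}\On(u,x_u),\qquad
  \Off_\omega(B)=\bigcup_{u\in B}\Off(u,x_u).
\]

\begin{lemma}\label{l:pin}
Let $(X_{P_{t+1}},S,V)$ satisfy $H(X_z|V)\le K$ for all $z$, and let $h=H(S|V)$.
There are random variables $(Y_u)_{u\in P_t}$ and $V_0$, jointly distributed with
$S$, such that
\begin{enumerate}[label=(\alph*)]
\item $H(Y_u|V_0)\le K$ for all $u$, and $H(S|V_0)\le h$;
\item $H(S|Y_A,V_0)\le\E_\omega H(S|X_{\On_\omega(A)},V)$ for all $A\subset P_t$;
\item $H(S|Y_{P_t\setminus D},V_0)\ge
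       \E_\omega H(S|X_{P_{t+1}\setminus\Off_\omega(D)},V)$ for all
       $D\subset P_t$;
\item for all $B,C,D\subset P_t$ with $B\cap D=\emptyset$,
\[
  I(Y_D:Y_B,S\,|\,Y_C,V_0)\le\frac{2|D|}{T^2}\big((|B|+2m)K+h\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\omega$ independent of $(X_{P_{t+1}},S,V)$. Let $\Pi(\omega)$ consist of the
literals in $\On_\omega(P_t)$ and of the cells $\cell(c,x)$ with $x\in F_c$, for
all $c$. Define
\[
  Y_u=X_{\cell(\chi(u),x_u)},\qquad V_0=(\omega,V,X_{\Pi(\omega)}).
\]
Every entropy conditioned on $V_0$ is an average over the values of $\omega$.
Parts~(a) and~(b) hold because conditioning does not increase entropy. The set
$\Off_\omega(D)$ is disjoint from $\Pi(\omega)$, and it contains no cell
$\cell(\chi(u),x_u)$ with $u\notin D$. This gives~(c).

By the chain rule, it suffices to prove~(d) for $D=\{u\}$ with $u\notin B\cup C$.
Let $c=\chi(u)$, and fix all choices in $\omega$ except $x_u$ and $F_c$. Let $L$ be
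the set of addresses not assigned to the other nodes of color $c$. Then
$|L|\ge(1-\rho)N_t\ge T^2/2$. The pair $(F_c,x_u)$ can be generated by ordering $L$
uniformly at random, choosing $k\in[|L|]$ uniformly, and taking the first $k$
addresses and the next one.

Write $Z_x=X_{\cell(c,x)}$, and let $\Lambda$ be the tuple of the variables of all
$2m$ literals of $u$. Let $V^*$ consist of $V$, $Y_C$, and the variables of
$\Pi(\omega)$ other than the literals of $u$ and the cells $\cell(c,\cdot)$. The
tuples $Y_B$, $\Lambda$ and $V^*$ are the same for all values of $(F_c,x_u)$. The
condition in~(d) consists of $V^*$, $Z_{F_c}$ and a part of $\Lambda$. So,
by~\eqref{eq:app-move} and~\eqref{eq:app-order}, the average over $(F_c,x_u)$ of
the mutual information in~(d) is at most
\begin{align*}
  \E\,I(Z_{x_u}:Y_B,S,\Lambda\,|\,Z_{F_c},V^*)
  &=\frac1{|L|}\,I(Z_L:Y_B,S,\Lambda\,|\,V^*)\\
  &\le\frac{H(Y_B,S,\Lambda|V)}{|L|}\le\frac{(|B|+2m)K+h}{|L|}.
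\end{align*}
It remains to average over the choices that we fixed.
\end{proof}

\section{Inequalities with precision $(\lambda/T)^j$}\label{s:induction}
In this section we combine Lemma~\ref{l:struct} with Lemma~\ref{l:pin} and show
that $2^j-1$ layers of the circuit gain a factor $(T/\lambda)^j$.

\begin{lemma}\label{l:induction}
Let $j\ge0$, $b=a+2^j-1\le d$ and $v\in P_a$. There is a random set
$D_b(v)\subset P_b$ such that
\begin{enumerate}[label=(\alph*)]
\item $D_b(v)$ always blocks $v$ and consists of at most $(m+1)^{b-a}$ descendants
  of $v$;
\item the test $\big(A_b(v),D_b(v)\big)$ on $P_b$ is
  $\big((\lambda/T)^j,\lambda^j\rho\big)$-hard.
\end{enumerate}
\end{lemma}

The rest of the section is a proof of this lemma by induction on $j$. For $j=0$
take $D_a(v)=\{v\}$. Then~\eqref{eq:hard} follows from
$H(S|V)\le H(S|X_v,V)+H(X_v|V)$.

Assume that the lemma holds for $j$, and put $\alpha=(\lambda/T)^j$ and
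$\delta=\lambda^j\rho$. Let $b=a+2^{j+1}-1\le d$ and $v\in P_a$. Put
\[
  a'=a+2^j-1,\qquad a''=a'+2^j-1=b-1,\qquad Q=P_{a''},\qquad g=(m+1)^{2^j-1}.
\]
Since $g^2(m+1)\le G$, we have $g\le G$ and $g^2+2m\le2G$.

\subsection{The test}
Take independently the random sets
\[
  A'=A_{a'}(v),\quad D'=D_{a'}(v),\qquad
  A_u=A_{a''}(u),\quad D_u=D_{a''}(u)\quad(u\in P_{a'}),
\]
and the choices $\omega$ for the layer $t=a''$. All these sets have size at most
$g$. Put
\[
  A''=\bigcup_{u\in A'}A_u,\qquad D''=\bigcup_{u\in D'}D_u,\qquad
  D_b(v)=\Off_\omega(D'').
\]
Assertion~(a) follows from Lemma~\ref{l:circuit}(b). The set $A''$ is distributed
as $A_{a''}(v)$. It is rainbow, so $\omega$ gives its nodes independent uniform
addresses. Hence $\On_\omega(A'')$ is distributed as $A_b(v)$.

To prove~(b), let $(X_{P_b},S,V)$ satisfy $H(X_z|V)\le K$ for all $z$, and let
$h=H(S|V)$. Let $(Y_z)_{z\in Q}$ and $V_0$ be given by Lemma~\ref{l:pin}. Then
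\begin{align}
  \E\,H(S|Y_{A''},V_0)&\le\E\,H(S|X_{A_b(v)},V),\label{eq:pin-A}\\
  \E\,H(S|X_{P_b\setminus D_b(v)},V)&\le\E\,H(S|Y_{Q\setminus D''},V_0).
  \label{eq:pin-D}
\end{align}

\subsection{The new shares}
Number the colors of the layer $P_{a'}$ as $1,\dots,r$, where $r\le G$. Let $Q_c$
be the set of nodes of $Q$ whose color begins with the color numbered $c$. The sets
$Q_c$ are disjoint, and $A_u,D_u\subset Q_{\chi(u)}$.

Fix a value of the family $\mathbf D=(D_u)_{u\in P_{a'}}$. Define
\[
  \Pi_c=Q_c\setminus\bigcup_{w}D_w,\qquad
  V_c=(V_0,Y_{\Pi_1},\dots,Y_{\Pi_c}),\qquad
  Z_u=Q_{\chi(u)}\setminus\bigcup_{w\ne u}D_w,
\]
where $w$ ranges over $P_{a'}$. The set $\Pi_c$ is the part of $Q_c$ that we make
public, and $Z_u$ is the part available to the node $u$. Note that
\begin{equation}\label{eq:base}
  Z_u\setminus D_u=\Pi_{\chi(u)}.
\end{equation}

We construct variables $W_u$, $u\in P_{a'}$, one color at a time. If
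$\Pr[u\in A']=0$, let $W_u$ be constant. Otherwise let $c=\chi(u)$, and suppose that
$W_w$ is already defined for $\chi(w)<c$. Let $\xi_u$ be a random variable,
independent of everything else, with the distribution of
\[
  \big(A',\,(A_w)_{w\in A',\,\chi(w)>c}\big)
\]
conditioned on the event $u\in A'$. Using the sets recorded in $\xi_u$, put
\[
  U_u=\big(\xi_u,\ (W_w)_{w\in A',\,\chi(w)<c},\ (Y_{A_w})_{w\in A',\,\chi(w)>c}\big).
\]
Apply Lemma~\ref{l:struct} to the $(\alpha,\delta)$-hard test $(A_u,D_u)$ on $Q$.
As shares take $Y_z$ for $z\in Z_u$ and constants for $z\notin Z_u$. Take $U_u$ in
the role of $U$, and $V_{c-1}$ in the role of $V$. Let $W_u$ be the resulting
variable. The construction has two properties.
\begin{enumerate}[label=(\roman*)]
\item\label{p:channel} Each $W_u$ is obtained from $(Y_{Z_u},V_{\chi(u)-1})$ by its
  own channel. The earlier variables $W_w$ affect the definition of this channel,
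  but they are not among its inputs. In particular, all $W_u$ are independent given
  $(Y_Q,S,V_0)$.
\item\label{p:fresh} The set $Z_u$ and the distribution of
  $(Y_{Z_u},S,U_u,V_{\chi(u)-1})$ are determined by $(D_w)_{w\ne u}$. By
  Remark~\ref{r:no-D}, so is the channel that produces $W_u$.
\end{enumerate}
The next three claims say that the new shares are correct, small and private.

\begin{claim}\label{cl:correct}
$\E\,H(S|W_{A'},V_r)\le\E\,H(S|Y_{A''},V_0)+G\big(\alpha K/T+\delta h+G\rho h\big)$,
where the average on the left is over $A'$ and $\mathbf D$.
\end{claim}
\begin{proof}
For $0\le c\le r$ let
\[
  \varepsilon_c=\E\,H\big(S\,\big|\,V_c,\ (W_w)_{w\in A',\,\chi(w)\le c},\
  (Y_{A_w})_{w\in A',\,\chi(w)>c}\big).
\]
The two averages in the claim are $\varepsilon_r$ and $\varepsilon_0$. Since
$r\le G$, it suffices to prove that
\begin{equation}\label{eq:hybrid}
  \varepsilon_c-\varepsilon_{c-1}\le\alpha K/T+\delta h+G\rho h .
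\end{equation}
The set $A'$ is rainbow, so it has at most one node of color $c$. We
prove~\eqref{eq:hybrid} conditionally on which node this is. If there is none, the
only change is that $V_{c-1}$ is replaced by $V_c$, and the difference is at most
zero.

Suppose that this node is $u$, and fix also the sets $(D_w)_{w\ne u}$. The sets
$A_u$ and $D_u$ keep their distributions. By~\eqref{eq:base}, the conditional
values of $\varepsilon_c$ and $\varepsilon_{c-1}$ are, respectively,
\[
  \E_{D_u}H(S|U_u,W_u,Y_{Z_u\setminus D_u},V_{c-1})
  \qquad\text{and}\qquad
  \E_{A_u}H(S|U_u,Y_{A_u},V_{c-1}).
\]
By property~\ref{p:fresh} and Lemma~\ref{l:struct}(b), the first of them is at most
\[
  \E_{A_u}H(S|U_u,Y_{A_u\cap Z_u},V_{c-1})+\alpha K/T+\delta h .
\]
Replacing $A_u\cap Z_u$ by $A_u$ changes this average by at most
$h\cdot\Pr[A_u\not\subset Z_u]$. The set $\bigcup_{w\ne u}D_w$ has at most
$g|P_{a'}|$ elements, and each of them is a descendant of a node
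$w\in P_{a'}\setminus\{u\}$. By Lemma~\ref{l:circuit}(c) and~(d),
\[
  \Pr[A_u\not\subset Z_u]\le g|P_{a'}|/N_{a'}\le G\rho .
\]
This proves~\eqref{eq:hybrid}.
\end{proof}

\begin{claim}\label{cl:small}
For every value of $\mathbf D$ and every $u\in P_{a'}$,
\[
  I\big(W_u:W_{P_{a'}\setminus\{u\}},S\,\big|\,V_r\big)\le K':=\frac{4G^2K+2Gh}{T}.
\]
\end{claim}
\begin{proof}
We may assume that $\Pr[u\in A']>0$. Let $c=\chi(u)$. Then
\begin{align*}
  I\big(W_u:W_{P_{a'}\setminus\{u\}},S\,\big|\,V_r\big)
  &\le I\big(W_u:W_{P_{a'}\setminus\{u\}},S,Y_Q\,\big|\,V_c\big)
    &&\text{by~\eqref{eq:app-move}}\\
  &= I(W_u:Y_{Z_u}|V_c)
    &&\text{by property~\ref{p:channel}}\\
  &\le T\cdot I(U_u,S:Y_{Z_u}|V_c)
    &&\text{by Lemma~\ref{l:struct}(c)}\\
  &\le T\cdot I(U_u,S:Y_{D_u}|V_c)
    &&\text{by~\eqref{eq:base}.}
\end{align*}
The last mutual information is an average over the values of $\xi_u$. Fix such a
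value and put
\[
  B=\bigcup_{w\in A',\,\chi(w)<c}D_w\ \cup\bigcup_{w\in A',\,\chi(w)>c}A_w .
\]
Then $|B|\le g^2$, and $B$ is disjoint from $Q_c$, hence from $D_u$. For $w\in A'$
with $\chi(w)<c$, the input of the channel that produces $W_w$ is a part of
$(Y_{D_w},V_c)$, by~\eqref{eq:base}. So $U_u$ is obtained from $(Y_B,V_c)$ by a
channel. By~\eqref{eq:app-dp} and Lemma~\ref{l:pin}(d), with
$C=\Pi_1\cup\dots\cup\Pi_c$, the mutual information for this value of $\xi_u$ is at
most
\[
  I(Y_B,S:Y_{D_u}|V_c)\le\frac{2g}{T^2}\big((g^2+2m)K+h\big)
  \le\frac{4G^2K+2Gh}{T^2}.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:private}
$H(S|Y_{Q\setminus D''},V_0)\le H(S|W_{P_{a'}\setminus D'},V_r)$ for all values of
$\mathbf D$ and $D'$.
\end{claim}
\begin{proof}
The set $D''$ is disjoint from every $\Pi_c$, and from every $Z_w$ with
$w\notin D'$. By property~\ref{p:channel}, the pair $(W_{P_{a'}\setminus D'},V_r)$
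is therefore obtained from $(Y_{Q\setminus D''},V_0)$ by a channel. The claim
follows from~\eqref{eq:app-dp}.
\end{proof}

\subsection{End of the proof of Lemma~\ref{l:induction}}
By the induction hypothesis, the test $(A',D')$ on $P_{a'}$ is
$(\alpha,\delta)$-hard. For each value of $\mathbf D$ we apply it to the shares
$W_u$, the secret $S$ and the condition $V_r$. Lemma~\ref{l:reduce} and
Claim~\ref{cl:small} allow us to use the bound $K'$. Averaging over $\mathbf D$, we
get
\[
  \E\,H(S|W_{P_{a'}\setminus D'},V_r)\le\E\,H(S|W_{A'},V_r)+\alpha K'+\delta h .
\]
We bound the left-hand side from below by Claim~\ref{cl:private}
and~\eqref{eq:pin-D}. We bound the right-hand side from above by
Claim~\ref{cl:correct} and~\eqref{eq:pin-A}. This gives
\begin{align*}
  \E\,H(S|X_{P_b\setminus D_b(v)},V)
  &\le\E\,H(S|X_{A_b(v)},V)+\frac{(G+4G^2)\alpha}{T}\,K\\
  &\quad+\Big((G+1)\delta+G^2\rho+\frac{2G\alpha}{T}\Big)h .
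\end{align*}
The coefficient of $K$ is at most $\lambda\alpha/T=(\lambda/T)^{j+1}$. We have
$\rho\le\delta$, and $\alpha/T\le\lambda^j/T\le\delta$ by~\eqref{eq:params}. So the
coefficient of $h$ is at most $(G^2+3G+1)\delta\le\lambda^{j+1}\rho$. This
completes the induction.\qed

\section{Lower bounds on the size of shares}\label{s:bounds}
Apply Lemma~\ref{l:induction} to the root, with $j=J$ and a constant $V$. The
activating set of the root is always authorized in $\Gamma=\Gamma(m,J)$, and the
complement of its blocking set never is. Since $\lambda^J\rho=1/\lambda$, all
random variables $S$ and $(X_z)_{z\in P_d}$ satisfy
\begin{equation}\label{eq:final}
  \min_{A\in\Gamma}I(S:X_A)-\max_{B\notin\Gamma}I(S:X_B)
  \le\Big(\frac\lambda T\Big)^{J}\max_z H(X_z)+\frac{H(S)}{\lambda}.
\end{equation}
For a perfect scheme the left-hand side equals $H(S)$. Therefore
\begin{equation}\label{eq:ratio}
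  \sigma\big(\Gamma(m,J)\big)\ge\frac45\Big(\frac T\lambda\Big)^{J}.
\end{equation}
Both inequalities remain true if we add participants on which the access structure
does not depend.

We have $N_{d-1}\le|P_d|\le N_d$, and so
\begin{equation}\label{eq:count}
  T^2\le|P_d|\le T^2\lambda^{(J+2)d}.
\end{equation}
Each node of $P_t$, $t<d$, is a disjunction of $N_t$ conjunctions of $m+1$ nodes.
Both $|P_t|$ and $N_t$ are at most $|P_d|$. Thus the circuit has depth $2d$ and size
at most $d(m+2)|P_d|^2$. It remains to choose the parameters.

\thconst*
\begin{proof}
For fixed $J$ we have $\lambda=m^{O(1)}$. So $(m,J)$ is admissible for all large
$m$ divisible by $4$, and $2^{m/2}\le|P_d|\le2^{m/2}m^{O(1)}$ by~\eqref{eq:count}.
Take the largest such $m$ with $|P_d|\le n$, and add $n-|P_d|$ dummy participants.
Then $m=O(\log n)$ and $T\ge\sqrt n/(\log n)^{O(1)}$. Now apply~\eqref{eq:ratio}.
\end{proof}

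\thmain*
\throbust*
\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:robust}]
For $m$ divisible by $4$, let $J$ be the largest integer with $J^34^J\le m$. Then
$J=(\frac12+o(1))\log m$, and $\log\lambda=O(d\log m)=O(J2^J)$. Hence
\[
  \log\lambda^{(J+2)d}=O(J^24^J)=O(m/J)=o(m).
\]
So $(m,J)$ is admissible for large $m$, and $|P_d|=2^{(1/2+o(1))m}$
by~\eqref{eq:count}.

Given $n$, take the largest $m$ with $|P_d|\le n$, and let $\Gamma_n$ be
$\Gamma(m,J)$ with $n-|P_d|$ dummy participants. Then $m=(2+o(1))\log n$, the
circuit has size $n^{2+o(1)}$, and
\[
  T/\lambda=n^{1/2-o(1)},\qquad J=\big(\tfrac12+o(1)\big)\log\log n,\qquad
  \lambda\to\infty .
\]
Consequently $(T/\lambda)^J=n^{(1/4-o(1))\log\log n}$. Theorem~\ref{th:main}
follows from~\eqref{eq:ratio}, and Theorem~\ref{th:robust}
from~\eqref{eq:final}.
\end{proof}

\appendix
\section*{Appendix: Shannon-type inequalities used in the proofs}
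Everything in this list is a consequence of the chain rule and the non-negativity
of conditional mutual information. A variable can be moved out of the condition:
\begin{equation}\label{eq:app-move}
  I(X:Y|Z,V)\le I(X:Y,Z|V).
\end{equation}
Expanding a joint entropy by the chain rule and enlarging each condition, we get
\begin{equation}\label{eq:app-han}
  H(S_0,\dots,S_T|V)\ge\sum_{t=0}^T H\big(S_t\,\big|\,(S_i)_{i\ne t},V\big).
\end{equation}
If $R_1,\dots,R_T$ are independent given $(X,V)$, then their entropy is additive
given $(X,V)$ and subadditive given $V$. Hence
\begin{equation}\label{eq:app-copies}
  I(R_1,\dots,R_T:X|V)\le\sum_{t=1}^T I(R_t:X|V).
\end{equation}
If $W$ is obtained from $(Z,V)$ by a channel, then we have the data processing
inequalities
\begin{equation}\label{eq:app-dp}
  H(S|Z,V)\le H(S|W),\qquad I(W,S:X|V)\le I(Z,S:X|V).
\end{equation}
Finally, order a finite set $L$ and choose $k\in[|L|]$ uniformly. Let $F$ be the
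set of the first $k$ elements, and let $x$ be the next one. For every ordering, and
hence for a random one, the chain rule gives
\begin{equation}\label{eq:app-order}
  \E\,I(Z_x:R|Z_F,V)=\frac1{|L|}\,I(Z_L:R|V).
\end{equation}

\end{document}
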